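\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Mainf}[Thm]{First Main Theorem}
\newtheorem{Mains}[Thm]{Second Main Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}
\newcommand{\B}[1]{\mathbb{#1}}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\backslash}
\newcommand{\sm}{\smallsetminus}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bz}{\mathbf{0}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}

\begin{document}

\title[$P$-adic uniformization at deep level]
{$P$-adic uniformization of unitary Shimura varieties:\\
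regular models and universal coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorems of Varshavsky and Rapoport--Zink, certain unitary Shimura varieties are quotients
of products of Drinfeld's coverings of the $p$-adic upper half-space. We strengthen this in two
ways, in every dimension, for every $p$, and at arbitrarily deep level. First, we show that
Drinfeld's coverings have formal models with toric singularities, and we extend the uniformization
to Cohen--Macaulay integral models. For quotients of one ball, and for products in which wild
ramification is confined to one factor, we obtain regular projective models with normal crossings.
Second, we show that the geometric components of Drinfeld's coverings are contractible. Hence the
$p$-adic uniformization is the universal covering at every level.
\end{abstract}
\maketitle

\section{Introduction}

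Over $\B{C}$, a connected component of a compact Shimura variety of small level is the quotient
of a Hermitian symmetric domain by a lattice. The domain is contractible, so this
uniformization is intrinsic and determines the homotopy type of the variety.

Some quotients of products of balls also have a $p$-adic uniformization. When the level is maximal
at the relevant primes, the uniformizing space is a product of Drinfeld upper half-spaces $\Omega$.
Two properties make this description useful: $\Omega$ has an explicit regular formal model
$\wh\Omega$, and $\Omega$ retracts onto a Bruhat--Tits building. At deeper level one has to replace
$\Omega$ by Drinfeld's coverings $\Sigma^n$, which are wildly ramified along the special fiber for
$n\ge2$. The uniformization theorem then gives no control of the singularities of any integral
model. Nor does it say whether the uniformizing space is the universal covering.

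This paper establishes both properties for all the $\Sigma^n$. We prove that the normalization of
$\wh\Omega$ in $\Sigma^n$ has toric singularities and becomes log regular after one canonical
blow-up. We also prove that each geometric component of $\Sigma^n$ retracts onto the building.
The resulting forms of the uniformization theorem are Theorems \ref{T:first} and \ref{T:second}.

The uniformization itself goes back to Cherednik \cite{Ch} and Drinfeld \cite{Dr2} for curves, and
to Rapoport--Zink \cite{RZ} and Varshavsky \cite{V1,V2} in higher dimension. We use it in the form
of \cite[Thm.~2.13]{V2}. Later work has greatly enlarged the class of Shimura data: see \cite{PR}
and \cite{SW} for integral models with parahoric level, \cite{DHKZ} for Igusa stacks, and \cite{RW}
for unitary Shimura curves. The relation between buildings and general period domains is studied
in \cite{SZ}.

Much less is known about models of $\Sigma^n$. The tame covering $\Sigma^1$ was described by
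Teitelbaum \cite{Te}, Wang \cite{Wa} and Junger \cite{Ju}. Genestier \cite{Ge} gave equations for
the tower in equal characteristic. For the Lubin--Tate tower, regular models come from Drinfeld
level structures \cite{Dr1}, and Weinstein \cite{We} found semistable models in the case of curves.
Drinfeld level structures require a formal group of dimension one, so they do not apply to
$\Sigma^n$. General resolution of singularities gives regular models only for curves and surfaces
\cite{CP}. To our knowledge, neither a regular model nor the homotopy type was known at wild
level in arbitrary dimension.

The main idea is to adjoin roots of the components of the special fiber, each up to a variable
unit, and to rescale the coordinates of the universal formal group by monomials in these roots.
Modulo the roots the group becomes additive, and the equations of its torsion points
can be checked to be smooth. Two further ideas are borrowed. The blow-up is a case of the
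torification of Abramovich--de Jong \cite{AJ} (see also \cite{AT}). The lemma used to lift the
retraction is a version for polydiscs of Raynaud's theorem on coverings of curves by $p$-groups
\cite{Ra}. We prove both in the form we need.

Section 2 contains the statements and Section 3 the proofs. Section 4 explains what remains open;
in particular, we do not construct semistable models. The lemma on polydiscs is proved in the
appendix.

\medskip
\centerline{\bf Notation and conventions}

1) For a $p$-adic field $L$, we write $\breve L$ for the completion of its maximal unramified
extension, $\C{O}_L$ and $\breve{\C{O}}_L$ for the rings of integers, and $k$ for the residue
field of $\breve L$.

2) Analytic spaces are Berkovich spaces. The words ``contractible'' and ``universal covering'',
and the symbol $\pi_1$, refer to the underlying topological space.

3) Monoids are fine and saturated.

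4) Algebras topologically of finite type over $\breve{\C{O}}_L$ are excellent \cite{Va}. We use
freely that normalization commutes with regular base change, in particular with completion.

\section{Statement of the results}

\begin{Emp}
The global data are those of \cite[\S2]{V2}. Thus $K/F$ is a CM extension, $d\ge2$, and $D^{int}$
is a central simple $K$-algebra of degree $d$ with an involution of the second kind. The involution
has signature $(d-1,1)$ at $r\ge1$ real places of $F$ and is definite at the others. Let $E$ be the
reflex field of the Shimura datum \cite[2.2]{V2}, let $v\mid p$ be a prime of $E$, and let $X$ be
the canonical model, at infinite level, over $E_v\subset\B{C}_p$.

The $r$ indefinite places and $v$ determine primes $w_1,\dots,w_r$ of $K$. We assume that they lie
over distinct primes $v_i$ of $F$ which split in $K$, and that $D^{int}$ has invariant $1/d$ at
each $w_i$. Put $L_i=K_{w_i}$; then $E_v$ is the composite of the $L_i$. The group acting on $X$ is
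$\prod_i\wt D_i^\times\times\C{G}'$, where $\wt D_i=D^{int}\otimes_KL_i$ and $\C{G}'$ collects the
remaining factors. Let $G$ be the totally definite group of unitary similitudes of \cite[2.7]{V2}.
Its group of finite adelic points is $\prod_i\GL_d(L_i)\times\C{G}'$.
\end{Emp}

\begin{Emp}
Let $L$ be a $p$-adic field with uniformizer $\pi$ and residue field $\B{F}_q$. Let $\wt D$ be the
central skew field over $L$ of invariant $1/d$. Its maximal order is
$\C{O}_{\wt D}=\C{O}_d[\Pi]$, where $\C{O}_d/\C{O}_L$ is unramified of degree $d$ with Frobenius
$\sigma$, $\Pi^d=\pi$, and $\Pi a=\sigma(a)\Pi$.

Let $\wh\Omega$ be Drinfeld's formal scheme of relative dimension $d-1$, taken over
$\breve{\C{O}}_L$, and let $\Omega$ be its generic fiber. By \cite{Dr2}, $\wh\Omega$ carries a
universal special formal $\C{O}_{\wt D}$-module $\B{X}$, of dimension $d$ and height $d^2$. Put
$\Sigma^0=\Omega$. For $n\ge1$, let $\Sigma^n$ be the complement of $\B{X}[\Pi^{n-1}]$ in the
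generic fiber of $\B{X}[\Pi^n]$. It is a finite \'etale Galois covering of $\Omega$ with group
$H_n=(\C{O}_{\wt D}/\Pi^n)^\times$. We denote by $\wh\Sigma^n$ the normalization of $\wh\Omega$ in
$\Sigma^n$. A subscript $i$ on these objects means that $L=L_i$.
\end{Emp}

\begin{Emp}\label{E:unif}
For $\bn=(n_1,\dots,n_r)$ put
$U_\bn=\prod_i\ker(\C{O}_{\wt D_i}^\times\to(\C{O}_{\wt D_i}/\Pi_i^{n_i})^\times)$. For a compact
open subgroup $S\subset\C{G}'$ put $X_{S,\bn}=(U_\bn\times S)\bs X$. Varshavsky's theorem
\cite[Thm.~2.13]{V2} provides Hecke-equivariant isomorphisms over $E_v$
\begin{equation}\label{eq:V}
X_{S,\bn}^{an}\cong S\bs\Big[\prod_{i=1}^r\Sigma_i^{n_i}\otimes_{L_i}E_v\times\C{G}'\Big]/G(F).
\end{equation}

Fix $\bn$. Every sufficiently small $S$ has the following two properties, and we then say that $S$
is \emph{small for} $\bn$.

i) Replacing $\Omega_i$ by $\wh\Omega_i$ in \eqref{eq:V} defines a projective model
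$\C{X}_{S,\bz}$ of $X_{S,\bz}$ over $\C{O}_{E_v}$. Over $\breve{\C{O}}_{E_v}$, its formal
completion is a disjoint union of quotients of $\prod\wh\Omega_i$ by torsion-free irreducible
cocompact lattices in $\prod\PGL_d(L_i)$, and the quotient maps are local isomorphisms.

ii) The pull-back of $X_{S,\bn}$ along each of these quotient maps is $\prod\Sigma_i^{n_i}$.

For i) see \cite[App.~1]{Mu} and \cite[Prop.~2.8 and Lem.~2.9]{V2}. Property ii) holds once the
units of $K$ lying in $S$ also lie in $U_\bn$, and this can be arranged by Chevalley's theorem
\cite{Che}.
\end{Emp}

\begin{Emp}\label{E:toric}
Call a noetherian local ring $A$ \emph{toric} if there are a monoid $P$ without nontrivial units
and a homomorphism $\alpha:P\to(A,\cdot)$ such that $A/\alpha(P\sm0)A$ is a regular local ring of
dimension $\dim A-\operatorname{rk}P$. This is Kato's log regularity for the chart $\alpha$. Toric
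rings are normal and Cohen--Macaulay \cite[4.1]{Ka}.

Call a flat scheme or formal scheme over $\breve{\C{O}}_L$ \emph{toroidal} if, at every closed point
of the special fiber, it has such a chart for which the locus where all of $\alpha(P)$ is
invertible is the generic fiber. This means that it is log regular for the log structure defined by
its special fiber \cite[11.6]{Ka}. The elements of $\alpha(P)$ then divide powers of $\pi$, so the
condition depends only on the $\pi$-adic completions of the local rings.
\end{Emp}

\begin{Mainf}\label{T:first}
Let $S$ be small for $\bn$.

a) The variety $X_{S,\bn}$ has a flat projective Cohen--Macaulay model $\C{X}_{S,\bn}$ over
$\C{O}_{E_v}$ such that \eqref{eq:V} extends to an isomorphism of formal schemes
\[
\wh{\C{X}}_{S,\bn}\cong
S\bs\Big[\prod_{i=1}^r\wh\Sigma_i^{n_i}\otimes_{\C{O}_{L_i}}\C{O}_{E_v}\times\C{G}'\Big]/G(F).
\]
The map $\C{X}_{S,\bn}\to\C{X}_{S,\bz}$ is finite and flat, and is a universal homeomorphism on
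special fibers.

b) If $r=1$ and $n\ge1$, then $\C{X}_{S,n}$ is normal. Over $\breve{\C{O}}_{E_v}$, its local rings
at closed points are toric, and every component of its special fiber has multiplicity
$(q^d-1)q^{n-1}$.

c) Suppose that $r=1$, or more generally that $n_2,\dots,n_r\le1$ and $E_v/L_1$ is tamely
ramified. Then, for every $n_1$, the model $\C{X}_{S,\bn}$ is dominated by a regular projective
model of $X_{S,\bn}$ over $\C{O}_{E_v}$ whose reduced special fiber is a divisor with normal
crossings.
\end{Mainf}

The second theorem needs no assumption on ramification. Let $\C{B}$ be the Bruhat--Tits building
of $\prod\PGL_d(L_i)$. Let $\Sigma^\bn_{\B{C}_p}$ be the product of the spaces
$\Sigma_i^{n_i}\wh\otimes_{\breve L_i}\B{C}_p$, and write $\Omega_{\B{C}_p}$ for it when $\bn=\bz$.

\begin{Mains}\label{T:second}
a) For every $\bn$ and every subgroup $U$ with $U_\bn\subset U\subset U_\bz$, each connected
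component $\Sigma^\circ$ of $U\bs\Sigma^\bn_{\B{C}_p}$ has a canonical strong deformation
retraction onto a copy of $\C{B}$. In particular, $\Sigma^\circ$ is contractible.

b) Let $S$ be small for $\bz$, let $T$ be any open subgroup of $U_\bz\times S$, and let $Y$ be a
connected component of $(T\bs X)_{\B{C}_p}$. Then the universal covering of $Y^{an}$ is one of the
spaces $\Sigma^\circ$, and $\Gamma=\pi_1(Y^{an})$ is an arithmetic lattice in $\prod\PGL_d(L_i)$.
Moreover, $Y^{an}$ has a strong deformation retraction onto a copy of $\Gamma\bs\C{B}$.
\end{Mains}

As an application, the uniformization is unique among all analytic spaces, symmetric or not.

\begin{Cor}
Let $Y$ and $\Gamma$ be as above.

a) Suppose that $\dim Y\ge2$ and $Y^{an}\cong\Gamma'\bs\Omega'$, where an infinite group $\Gamma'$
acts freely and properly discontinuously on a connected analytic space $\Omega'$. Then
$\Omega'\cong\Sigma^\circ$ and $\Gamma'\cong\Gamma$.

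b) The dual complex of any proper strictly semistable model of $Y$ is homotopy equivalent to
$\Gamma\bs\C{B}$.
\end{Cor}

\begin{proof}
In a), $\Omega'$ is the quotient of $\Sigma^\circ$ by a normal subgroup of infinite index in
$\Gamma$. The lattice $\Gamma$ is irreducible, torsion-free and of rank $\dim Y\ge2$, so this
subgroup is trivial by the normal subgroup theorem \cite{Ma}. In b), the dual complex is a
deformation retract of $Y^{an}$ by \cite[Thm.~5.2]{Be3}.
\end{proof}

The First Main Theorem will be deduced from the following local statement.

\begin{Thm}\label{T:local}
Let $n\ge1$.

a) The local rings of $\wh\Sigma^n$ at closed points are toric.

b) The map $\wh\Sigma^n\to\wh\Omega$ is finite and flat, and is a universal homeomorphism on special
fibers. Every component of the special fiber of $\wh\Sigma^n$ has multiplicity $(q^d-1)q^{n-1}$.

c) There is an open ideal $\C{J}$ on $\wh\Sigma^n$, stable under $\GL_d(L)\times\wt D^\times$, whose
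normalized blow-up is toroidal.
\end{Thm}

\section{Proof of the Main Theorems}

Steps 1--4 prove Theorem \ref{T:local}, Step 5 the First Main Theorem, and Steps 6--7 the Second.
Put
\[
N=q^d-1,\qquad Q=q^{n-1},\qquad e=NQ,
\]
so that $|H_n|=NQ^d$. In Steps 1--4 the indices $i,j$ lie in $\B{Z}/d$.

\medskip
{\bf Step 1.} We begin by choosing coordinates on $\B{X}$. Let $\mu\subset\C{O}_d^\times$ be the
group of $N$-th roots of unity. The Lie algebra of $\B{X}$ is a sum of line bundles $\C{L}_j$, where
$\zeta\in\mu$ acts on $\C{L}_j$ by $\zeta^{q^j}$. Locally, $\Pi:\C{L}_{j+1}\to\C{L}_j$ is
multiplication by a function $\delta_j$, and $\prod\delta_j=\pi$.

Fix a closed point $o\in\wh\Omega$, and let $R$ be the localization at $o$ of the coordinate ring of
an affine neighborhood. Let $I\ne\emptyset$ be the set of $j$ with $\delta_j(o)=0$. By Drinfeld's
theorem (\cite[\S2]{Dr2}, \cite[Ch.~3]{RZ}), $R$ is regular of dimension $d$, the $\delta_i$ with
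$i\in I$ are part of a regular system of parameters, and $\wh R$ is the universal deformation ring
of $\B{X}_o$. We call $o$ \emph{superspecial} if $I=\B{Z}/d$. Every component of the special fiber
contains such a point.

\begin{Emp}\label{E:cartier}
We use the Cartier theory of formal $\C{O}_L$-modules (\cite[\S\S1--2]{Dr2},
\cite[II.1--2]{BC}). The Cartier module $\B{M}$ of a special formal module over a local ring
consists of curves $\gamma(t)$, and $V^m[c]\gamma$ is the curve $\gamma(ct^{q^m})$. We have
$\B{M}=\bigoplus\B{M}_j$, where $\zeta\in\mu$ acts on $\B{M}_j$ by $[\zeta^{q^j}]$. Both $V$ and
$\Pi$ map $\B{M}_{j+1}$ to $\B{M}_j$. A homogeneous $V$-basis $\gamma_j\in\B{M}_j$ satisfies
structure equations
\begin{equation}\label{eq:str}
\Pi\gamma_{j+1}=\sum_{m\ge0}V^m[c_{j,m}]\gamma_{j+m},\qquad c_{j,0}=\delta_j .
\end{equation}

Conversely, every family $(c_{j,m})$ with $\prod c_{j,0}=\pi$ occurs in this way. We recall
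Drinfeld's argument (compare \cite[II.2.3]{BC}). Write \eqref{eq:str} as $\Pi\gamma=C\gamma$. Then
$C^d=[\pi]+VC'$, while $\pi-[\pi]=V\varepsilon F$ in the Cartier ring for a unit $\varepsilon$.
Define a reduced Cartier module with $V$-basis $\gamma$ by $\varepsilon F\gamma=C'\gamma$. As $V$
is injective on it, these equations are equivalent to $\pi\gamma=C^d\gamma$. So they are also
satisfied by $C\gamma$, and this defines $\Pi$. They are homogeneous, and this defines the action
of $\C{O}_d$.
\end{Emp}

Call a basis \emph{normalized} if $\gamma_j=\Pi\gamma_{j+1}$ for $j\notin I$. Such bases exist,
because $\delta_j$ is a unit for these $j$. For every $j$, let $l(j)\in\{1,\dots,d\}$ be minimal
with $j-l(j)\in I$, and put
\[
j^-=j-l(j),\qquad c_j=c_{j^-,\,l(j)}.
\]
The set $\B{Z}/d$ is the disjoint union of the \emph{blocks} $\{i^-+1,\dots,i\}$, $i\in I$.

\begin{Lem}\label{L:c}
a) For a normalized basis, $c_i$ is a unit for every $i\in I$.

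b) Let $R^+=\wh R[[t_j:j\in\B{Z}/d]]$. Then $\B{X}\otimes R^+$ has a normalized basis for which the
$d$ elements $c_j-c_j(o)$ are part of a regular system of parameters of
$R^+/(\delta_i:i\in I)$.
\end{Lem}

\begin{proof}
a) We may work over $k$. Each $\B{M}_j$ is then free of rank $d$ over $\breve{\C{O}}_L$, and the
maps $V,\Pi:\B{M}_{j+1}\to\B{M}_j$ have cokernels of length one. For $j\in I$ their images
coincide, so $\psi=V^{-1}\Pi$ is a semilinear automorphism of $\B{M}_{j+1}$.

Put $h=l(i)$. Then $\psi$ is bijective on $\B{M}_{i^-+1}/V^h\B{M}_{i+1}$. This quotient is killed by
$\pi=V^d\psi^d$, and has the $k$-basis $b_m=V^{m-1}\gamma_{i^-+m}$, $1\le m\le h$. We have
$\psi b_m=b_{m-1}$ for $m>1$. Hence the coefficient of $b_h$ in $\psi b_1$ is nonzero, and this
coefficient is $c_i^{1/q^{h-1}}$.

b) Start from a normalized basis over $\wh R$, and replace each $c_j$ by $c_j+t_j$ in
\eqref{eq:str}. By \ref{E:cartier} we obtain a deformation of $\B{X}_o$ over $R^+$ with a basis of
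the required kind. It is classified by a homomorphism $\iota:\wh R\to R^+$ which is the identity
modulo the $t_j$. Extend $\iota$ to an automorphism of $R^+$ by $t_j\mapsto t_j$, and transport the
basis by $\iota^{-1}$.
\end{proof}

Given a normalized basis, we take on $\B{X}$ the coordinates $x=(x_j)\mapsto\sum_j\gamma_j(x_j)$.
Then $\zeta\in\mu$ multiplies $x_j$ by $\zeta^{q^j}$. Say that a power series has \emph{type} $j$
if it transforms under $\mu$ as $x_j$ does. The $j$-th coordinate of the group law has type $j$.
The $j$-th coordinate $f_j(x)$ of $\Pi x$ has type $j+1$, and its linear term is $\delta_jx_{j+1}$.

\medskip
{\bf Step 2.} Next we rescale these coordinates. Let $R_0$ be $\wh R$ or $R^+$, with a normalized
basis. For $i\in I$, choose $u_i^0\in\breve{\C{O}}_L^\times$ and put
\[
R'=R_0[[\tau_i,\,u_i-u_i^0:i\in I]]/(\delta_i-u_i\tau_i^e),\qquad \fr{t}=(\tau_i:i\in I).
\]
The ring $R'$ is regular, and $R'/\fr{t}=(R_0/(\delta_i:i\in I))[[u_i-u_i^0]]$ is a power series
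ring over $k$. Let $\langle j\rangle\in\{0,\dots,d-1\}$ represent $j$, and define
\[
s_j=\prod_{i\in I}\tau_i^{\,q^{\langle j-1-i\rangle}}.
\]
Then
\begin{equation}\label{eq:s}
s_j^q=s_{j+1}\quad(j\notin I),\qquad s_i^q=\tau_i^Ns_{i+1}\quad(i\in I).
\end{equation}

\begin{Lem}\label{L:mon}
Let $x^b=\prod x_l^{b_l}$ be a monomial of type $j$, and put $s^b=\prod s_l^{b_l}$.

a) $s_j$ divides $s^b$. If $s^b=s_j$, then $x^b$ involves only $x_{j^-+1},\dots,x_j$.

b) If $x^b\ne x_j$, then $s_{j-1}^q$ divides $s^b$.
\end{Lem}

\begin{proof}
The exponent of $\tau_i$ in $s^b$ is $\nu_i=\sum_lb_lq^{\langle l-1-i\rangle}$. It is congruent
modulo $N$ to $q^{\langle j-1-i\rangle}$, which lies strictly between $0$ and $N$. So
$\nu_i\ge q^{\langle j-1-i\rangle}$. Equality for $i=j^-$ gives the second assertion of a).

By \eqref{eq:s}, b) needs proof only if $i=j-1\in I$. In that case $\nu_i\equiv1\pmod N$, and
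$\nu_i=1$ only for $x^b=x_j$. For all other monomials $\nu_i\ge1+N$.
\end{proof}

Let $\kappa\in\{1,q,\dots,Q\}$, and write $s^\kappa w$ for $(s_j^\kappa w_j)_j$. By
Lemma \ref{L:mon} b) and \eqref{eq:s}, the series
\[
\Phi_\kappa(w)_j=s_j^{-q\kappa}f_j(s^\kappa w)
\]
lie in the $\fr{t}$-adic completion $R'\langle w\rangle$ of $R'[w]$.

\begin{Lem}\label{L:phi}
Modulo $\fr{t}$ we have
\begin{equation}\label{eq:phi}
\Phi_\kappa(w)_j\equiv\epsilon_jw_{j+1}+c_j\,w_{j^-+1}^{\,q^{l(j)}},\qquad
\epsilon_j=\begin{cases}1&j\notin I,\\ u_j&j\in I,\ \kappa=Q,\\ 0&j\in I,\ \kappa<Q.\end{cases}
\end{equation}
\end{Lem}

\begin{proof}
By Lemma \ref{L:mon} a), the group law of $\B{X}$ stays integral in the coordinates
$w=s^{-\kappa}x$. Modulo $\fr{t}$ it is a commutative polynomial group law on $\B{A}^d$,
independent of $\kappa$, and $\Phi_\kappa$ is an endomorphism of it. By the second assertion of
Lemma \ref{L:mon} a), for $i\in I$ the $i$-th coordinate axis is a homomorphism from $\B{G}_a$.
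For $j\notin I$, the $j$-th axis is the composite of the $(j+1)$-st axis with $\Phi_\kappa$. Hence
all the axes are homomorphisms. Every point is the sum of its components along the axes, so the
reduced group is $\B{G}_a^d$ in the coordinates $w$.

It therefore suffices to check \eqref{eq:phi} on each axis. This is clear for the $(j+1)$-st axis
when $j\notin I$. For $i\in I$, equation \eqref{eq:str} gives
\[
\Pi\gamma_{i+1}(s_{i+1}^\kappa w)=
\sum_{m\ge0}\gamma_{i+m}\big(c_{i,m}\,s_{i+1}^{\kappa q^m}w^{q^m}\big).
\]
Divide the $m$-th argument by $s_{i+m}^{q\kappa}$. For $m=0$ the result is
$u_i\tau_i^{N(Q-\kappa)}w$. For $m$ between $1$ and the length of the block starting at $i+1$, it
is $c_{i,m}w^{q^m}$. For larger $m$ it is zero modulo $\fr{t}$.
\end{proof}

By \eqref{eq:phi} and Lemma \ref{L:c} a), the reduction of $\Phi_\kappa$ is finite free of degree
$q^d$, with basis the monomials $\prod_{i\in I}w_{i^-+1}^{a_i}$, $0\le a_i<q^{l(i)}$. Hence
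$\Phi_\kappa$ itself is a finite free endomorphism of $\Spf R'\langle w\rangle$ of degree $q^d$.
So the equations
\begin{equation}\label{eq:Z}
\Phi_{q^{n-m}}(w^{(m)})=w^{(m-1)}\quad(1\le m\le n),\qquad w^{(0)}=0,
\end{equation}
define a finite free $R'$-scheme $\C{Z}$ of degree $q^{dn}$. The formula $x=sw^{(n)}$ gives a map
$\C{Z}\to\B{X}[\Pi^n]_{R'}$. After inverting $\pi$ it is a closed immersion, and hence an
isomorphism, since the degrees agree.

The system $\Phi_Q(w^{(1)})=0$ is \'etale, as its Jacobian modulo $\fr{t}$ is $\pm\prod u_i$. So
its zero solution is open and closed. Let $\C{Z}^\times\subset\C{Z}$ be the part lying over the
other solutions. After inverting $\pi$, it is the pull-back of $\Sigma^n$. Formula \eqref{eq:phi}
has the following consequences.

\smallskip
(Z1) The functions $w^{(1)}_{i+1}$, $i\in I$, are units on $\C{Z}^\times$. Indeed, suppose that
the first coordinate of a block vanishes at a closed point. Then so do the rest of the block and
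the first coordinate of the next block, and so $w^{(1)}=0$.

(Z2) $\C{Z}^\times$ has exactly $N$ closed points, because $\Phi_\kappa$ is bijective on $k$-points
for $\kappa<Q$.

(Z3) If $o$ is superspecial, then all the $w_j^{(m)}$ are units on $\C{Z}^\times$. Thus $x_j$ is
$s_j$ times a unit.

\medskip
{\bf Step 3.} The following proposition is the central point of the argument.

\begin{Prop}\label{P:reg}
Take $R_0=R^+$ with the basis of Lemma \ref{L:c} b). Then $\C{Z}^\times$ is regular, and at each
closed point the $\tau_i$ are part of a regular system of parameters.
\end{Prop}

\begin{proof}
By flatness the $\tau_i$ form a regular sequence on $\C{Z}^\times$. So it suffices to prove that
$\C{Z}^\times$ is regular modulo $\fr{t}$. We check that the reductions of the equations
\eqref{eq:Z} have linearly independent differentials at each closed point. By the choice of the
basis, the differentials $dc_j$, $du_i$, $dw_j^{(m)}$ are linearly independent.

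For $i\in I$, the differential $du_i$ occurs only in the $i$-th equation with $m=1$. Its coefficient
there is $w^{(1)}_{i+1}$, which is nonzero by (Z1). We may therefore omit these equations. The
remaining ones split into systems in disjoint sets of variables, one for each block.

Number the indices of one block by $1,\dots,h$. Put $z_m=w_1^{(m)}$, and $z_m=0$ for $m\le0$. The
equations with index $l<h$ read
\[
w^{(m)}_{l+1}=w^{(m-1)}_l-c_lz_m^{q^l},
\]
and they eliminate the variables $w_l^{(m)}$ with $l>1$. The equations with index $h$ become
\[
g_m:=\sum_{l=1}^hc_l\,z_{m-h+l}^{\,q^l}-z_{m-h}=0\qquad(2\le m\le n).
\]
We are in characteristic $p$, so
\[
dg_m=\sum_{l=1}^hz_{m-h+l}^{\,q^l}\,dc_l-dz_{m-h}.
\]
For $m>h$, the term $dz_{m-h}$ occurs in $dg_m$ and in no other $dg_{m'}$. For $2\le m\le h$, the
form $dg_m$ is a combination of $dc_{h-m+1},\dots,dc_h$. Its first coefficient is a power of $z_1$,
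which is nonzero by (Z1). Hence the $dg_m$ are linearly independent.
\end{proof}

{\bf Step 4.} Now we return to $\wh\Sigma^n$. Let $A$ be the normalization of $R$ in $\Sigma^n$.
Grade $A[1/\pi][\tau_i^{\pm1}:i\in I]$ by $\B{Z}^I$, giving $\tau^{-a}$ the degree $a$. Put
$u_i=\delta_i\tau_i^{-e}$, and consider the regular graded subring
\[
R^\sharp=R[\tau_i,u_i^{\pm1}:i\in I].
\]
Its integral closure in $A[1/\pi][\tau_i^{\pm1}]$ is the finite $R^\sharp$-algebra
\[
B=\bigoplus_{a\in\B{Z}^I}\fr{a}_a\tau^{-a},\qquad
\fr{a}_a=\{f\in A[1/\pi]:f^e\in\delta^aA\}.
\]
In particular $B_0=A$.

For $R_0=R^+$, the rings $R'$ of Step 2 are power series rings over the completions of $R^\sharp$
at its maximal ideals above $\fr{m}_R$. By Proposition \ref{P:reg}, $\C{Z}^\times$ is normal, so
$\Spec(B\otimes_{R^\sharp}R')=\C{Z}^\times$. Thus at every maximal ideal above $\fr{m}_R$, the ring
$B$ is regular and flat over $R$, and the $\tau_i$ are part of a regular system of parameters.

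The ring $A$ is local. Indeed, the torus $(k^\times)^I$ acts transitively on the closed points of
$\Spec(R^\sharp\otimes_Rk)$, and by (Z2) there are $N$ points of $\Spec B$ above each of them. For
a fixed $i\in I$, the substitutions $\tau_i\mapsto\zeta\tau_i$ with $\zeta^N=1$ permute these $N$
points freely, since they multiply the unit $w^{(1)}_{i+1}$ by $\zeta^{-Q}$. So the closed points
of $\Spec(B\otimes_Rk)$ form a single orbit. Hence its ring of invariants $A\otimes_Rk$ has no
nontrivial idempotents.

A homogeneous $b\in B$ of degree $a$ is a unit if and only if $b^eu^{-a}\in A$ is one. Therefore
$\fr{M}=\sqrt{\fr{m}_AB}$ is spanned by the homogeneous non-units, and $B/\fr{M}\cong k[\Lambda]$.
Here $\Lambda\supset e\B{Z}^I$ is the group of degrees of homogeneous units. Choose such units
$b_\lambda$, multiplicatively in $\lambda\in\Lambda$.

The ring $B_{\fr{M}}$ is regular of dimension $d$, so $\fr{M}/\fr{M}^2$ is a free graded
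$k[\Lambda]$-module of rank $d$. By the graded Nakayama lemma, $\fr{M}$ has homogeneous generators
$y_1,\dots,y_d$, and we can include the $\tau_i$ among them. Let $J$ be the set of $l$ such that
$y_l$ is one of the $\tau_i$ or $\deg y_l\notin\Lambda$. We may assume that $\deg y_l=0$ for
$l\notin J$. Define
\[
P=\{a\in\B{N}^J:\deg y^a\in\Lambda\},\qquad \alpha(a)=y^a/b_{\deg y^a}\in A .
\]

\begin{proof}[Proof of Theorem \ref{T:local}]
a) For every $m$ we have $B=A[b_\lambda,y_l]+\fr{M}^m$, and $\fr{M}^m\subset\fr{m}_AB$ for large
$m$. Nakayama's lemma in each degree gives $B=A[b_\lambda,y_l]$. It follows that $\fr{m}_A$ is
generated by $\alpha(P\sm0)$ and the $d-|J|$ elements $y_l$, $l\notin J$. On the other hand,
$\alpha(P\sm0)A$ has the same radical as an ideal with $|J|$ generators. Hence $A/\alpha(P\sm0)A$
is regular of dimension $d-|J|=\dim A-\operatorname{rk}P$.

b) By a), $A$ is Cohen--Macaulay, so it is flat over the regular ring $R$. As $A$ is local for
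every $o$, the map of special fibers is a universal homeomorphism. In particular, exactly one
component of the special fiber of $\wh\Sigma^n$ lies over each component $\{\delta_i=0\}$. Its
multiplicity divides $e$, because $\delta_i=u_i\tau_i^e$ and $\tau_i$ is a regular parameter of
$B$. To see that it equals $e$, take $o$ superspecial. By (Z3), the order of $x_{i+1}\in\wh A$
along this component is $1/e$ times that of $\delta_i$.

c) For $a\in\B{N}^{\B{Z}/d}$, the formula for $\fr{a}_a$ defines an open coherent ideal on all of
$\wh\Sigma^n$. Let $\C{J}$ be the product of these ideals over all $a$ with $0\le a_j<e$. The group
$\GL_d(L)\times\wt D^\times$ permutes the divisors $\{\delta_j=0\}$, so it preserves $\C{J}$.

Let $W\to\Spec A$ be the normalized blow-up of $\C{J}$. Since
$\fr{a}_{a+ea'}=\delta^{a'}\fr{a}_a$, all the $\fr{a}_a$ become invertible on $W$. Since
$B=A[b_\lambda,y_l]$, each ideal $\fr{a}_a=\tau^aB_a$ with $a\ge0$ is generated by elements of
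$\alpha(P)$. So, \emph{for every choice} of the $y_l$, the scheme $W$ is a log blow-up of
$(\Spec A,\alpha)$, and it is therefore log regular (\cite[10.3]{Ka}, \cite[\S4]{Ni}). Its boundary
is the union of the special fiber and the zero loci of the functions $y_l^eu^{-\deg y_l}$, where
$l\in J$ and $y_l$ is not one of the $\tau_i$.

Let $z$ be a closed point of $W$. We choose the $y_l$ so that these extra zero loci lie in the
special fiber near $z$. For such an $l$ put $a=\deg y_l$. Choose $g\in B_a$ such that $\tau^ag$
generates $\fr{a}_a\C{O}_{W,z}$. As $a\notin\Lambda$, we have $g\in\fr{M}$. Replace $y_l$ by
$y_l+cg$, where $c\in\breve{\C{O}}_L$. For all but at most two residue classes of $c$, the new
system still generates $\fr{M}$, and $\tau^ay_l$ generates $\fr{a}_a\C{O}_{W,z}$. Then
\[
y_l^eu^{-a}=(\tau^ay_l)^e\delta^{-a}
\]
is invertible in $\C{O}_{W,z}[1/\pi]$. After doing this for each such $l$, the boundary at $z$ is
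the special fiber.
\end{proof}

{\bf Step 5.} We deduce the First Main Theorem. Let $\C{N}$ be the integral closure of the
structure sheaf of $\C{X}_{S,\bz}$ in $X_{S,\bn}$. By \ref{E:unif} ii), the product of the
$\wh\Sigma_i^{n_i}$ defines a $G(F)$-stable subalgebra of the pull-back of $\C{N}$ to the
uniformizing formal scheme. By cocompactness it contains $p^c\C{N}$ for some $c$, so it is
determined by a subsheaf of $\C{N}/p^c\C{N}$. Modulo $p^c$, the uniformization is a composite of an
unramified extension of the base and of local isomorphisms. Hence the subalgebra descends to a
coherent subalgebra of $\C{N}$. Let $\C{X}_{S,\bn}$ be its spectrum. The scheme $\C{X}_{S,\bz}$ is
a local complete intersection, so a) and b) follow from Theorem \ref{T:local}.

For c), the ideal $\C{J}$ of the first factor descends in the same way; if $n_1=0$, take the unit
ideal. Let $\C{X}'$ and $\fr{S}$ be the normalized blow-ups of $\C{X}_{S,\bn}$ and of
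$\wh\Sigma_1^{n_1}$ in this ideal.

For $i\ge2$, the degree of $\Sigma_i^{n_i}\to\Omega_i$ is prime to $p$. By Abhyankar's lemma,
$\wh\Sigma_i^{n_i}$ is Kummer log \'etale over $\wh\Omega_i$, hence log smooth over
$\breve{\C{O}}_{L_i}$. So the saturated fiber product $\fr{W}$ of these formal schemes over
$\breve{\C{O}}_{E_v}$ is log smooth. Since $E_v/L_1$ is tame, $\fr{W}$ is log smooth over
$\breve{\C{O}}_{L_1}$ as well. By Theorem \ref{T:local} c) and \cite[8.2]{Ka}, the saturated fiber
product of $\fr{S}$ and $\fr{W}$ over $\breve{\C{O}}_{L_1}$ is toroidal. In particular it is
normal, so it is the normalization of the ordinary product. It is therefore locally isomorphic to
the formal completion of $\C{X}'\otimes\breve{\C{O}}_{E_v}$.

By \ref{E:toric}, $\C{X}'$ is log regular in the \'etale topology, for the log structure defined by
its special fiber. Every noetherian log regular scheme has a log blow-up which is regular and whose
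boundary has normal crossings \cite[\S5]{Ni}. Such a blow-up of $\C{X}'$ is projective, and it is an
isomorphism on the generic fiber. This proves c). \qed

\medskip
{\bf Step 6.} We turn to the Second Main Theorem, and first determine the fibers of the coverings
over the building.

For one factor, the building is the space of homothety classes of norms on $L^d$. A point $x$ of
the half-space is given, up to a scalar, by an injective linear map $x:L^d\to\C{H}(x)$. It defines
the norm $\rho(x)=|x(\cdot)|$. The map $\rho$ is continuous and proper. It has a section $\theta$,
which is a closed embedding and sends a norm to the associated Gauss point \cite{Be2}. We use the
same letters for products, and write $\theta_0$ for the section over $\breve L$.

We need one further known fact. For $n\ge1$, the space $\Sigma^n\wh\otimes_{\breve L}\B{C}_p$ has
\begin{equation}\label{eq:comp}
m_n=(q-1)q^{\lceil n/d\rceil-1}
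\end{equation}
connected components, which $H_n$ permutes through the reduced norm. See \cite{BZ}, or combine
\cite{St} with \cite{FGL}.

\begin{Prop}\label{P:one}
Every point of $\theta(\C{B})\subset\Omega_{\B{C}_p}$ has exactly one preimage in $\Sigma^\circ$.
\end{Prop}

\begin{proof}
It is enough to treat $U=U_\bn$. Suppose first that $r=1$ and $n\ge1$. Every component maps onto
$\Omega_{\B{C}_p}$, so we must show that the fiber over $\theta(b)$ has at most $m_n$ points. The
number of points in a fiber is lower semicontinuous, so it suffices to treat a dense set of
$b\in\C{B}$.

Take $b$ in an open chamber. Then $\theta_0(b)$ reduces to a superspecial point, and it is a Gauss
point in the standard coordinates of the chamber, which are the $\delta_j$ up to units. We may
assume that the $d$ numbers $|\delta_j|$ are multiplicatively independent. They then form a basis
of the value group of $\C{H}(\theta_0(b))$. At a point of $\Sigma^n$ above $\theta_0(b)$, (Z3) and
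\eqref{eq:s} give
\begin{equation}\label{eq:val}
|\delta_j|=|x_j^q/x_{j+1}|^Q .
\end{equation}
This transformation of $\B{Z}^d$ has determinant $NQ^d=|H_n|$. So the covering is totally ramified
at $\theta_0(b)$, and there is only one point above it.

Now extend scalars to $\B{C}_p$. By \cite[1.3.6]{Be1}, the absolute Galois group of $\breve L$ acts
transitively on the fiber over $\theta(b)$. It commutes with $H_n$. Hence all points of this fiber
have the same stabilizer $H'$, which is thus normal in $H_n$. Modulo $|\B{C}_p^\times|$, the
relations \eqref{eq:val} define a transformation of $\B{Z}^d/\B{Z}(1,\dots,1)$ of determinant
$N'Q^{d-1}$, where $N'=N/(q-1)$. So $N'$ divides the ramification index at $\theta(b)$, and hence
$|H'|$. Therefore $H'$ contains an element $g$ whose image $\zeta\in\B{F}_{q^d}^\times$ has order
$N'$.

For $0<j<n$, identify $(1+\Pi^j\C{O}_{\wt D})/(1+\Pi^{j+1}\C{O}_{\wt D})$ with $\B{F}_{q^d}$.
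Modulo $\Pi^{j+1}$ we have
\begin{align*}
[g,\,1+a\Pi^j]&\equiv1+(\zeta^{1-q^j}-1)a\Pi^j,\\
[1+\Pi,\,1+a\Pi^{j-1}]&\equiv1+(a^q-a)\Pi^j\qquad(j\ge2).
\end{align*}
If $d\nmid j$, then $\zeta^{q^j-1}\ne1$, because $N'>q^{d-1}$. So $H'$ covers the whole $j$-th
graded piece. If $d\mid j$, then $H'$ covers the $(j-1)$-st piece, and the second formula shows that
it covers a subgroup of index at most $q$ in the $j$-th. Hence $[H_n:H']\le m_n$, as required.

For general $r$, let $b=(b_i)$. Choose a component $\Sigma_i^\circ$ of each factor, and let
$z_i\in\Sigma_i^\circ$ be the point above $\theta(b_i)$. Since $\B{C}_p$ is algebraically closed,
the tensor product norm on $\wh\bigotimes_i\C{H}(z_i)$ is multiplicative \cite[Cor.~3.14]{Po}. It
defines a point of $\prod\Sigma_i^\circ$ above $\theta(b)$. This point is fixed by the Galois group
of $\prod\Sigma_i^\circ\to\Omega_{\B{C}_p}$, so it is the only one.
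\end{proof}

{\bf Step 7.} It remains to lift the retraction. We recall it on $\Omega_{\B{C}_p}$ (compare
\cite{Be2}). For one factor and $0\le t<1$, let $\Psi(x,t)$ be the image of the Gauss point of the
polydisc
\[
\{x':|x'(a)-x(a)|\le t\,|x(a)|\text{ for all }a\in L^d\}
\]
in the projective space over $\C{H}(x)$. For several factors, use the product of these polydiscs.
The polydisc lies above $\rho^{-1}(\rho(x))$. Put $\Psi(x,1)=\theta\rho(x)$.

Let $\Delta\subset\C{B}$ be a closed chamber. Bases of the $L_i^d$ which are orthogonal for all
norms in $\Delta$ give affine coordinates $\xi=(\xi_l)$. For $x\in\rho^{-1}(\Delta)$, the polydisc
is defined by $|\xi_l-\xi_l(x)|\le t|\xi_l(x)|$. So for a polynomial $f$ and $0\le t\le1$,
\[
|f(\Psi(x,t))|=\max_a\,t^{|a|}\,\big|(\xi^a\partial^af/a!)(x)\big| .
\]
The sets $\rho^{-1}(\Delta)$ form a locally finite closed covering, so $\Psi$ is continuous. The
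right-hand side is nondecreasing in $t$, so $\Psi$ fixes $\theta(\C{B})$. Thus $\Psi$ is a strong
deformation retraction onto $\theta(\C{B})$, and it commutes with $\prod\PGL_d(L_i)$.

Let $\varphi:\Sigma^\circ\to\Omega_{\B{C}_p}$ be the projection. For $z\in\Sigma^\circ$ and $t<1$,
pull $\varphi$ back to the polydisc attached to $(\varphi(z),t)$, taken over $\C{H}(z)$. The point
$z$ gives a rational point of this covering, above the center. The component containing it is
geometrically connected. The group $U_\bz/U_\bn$ has a normal $p$-subgroup with abelian quotient of
order prime to $p$. So, by Proposition \ref{P:disc}, this component has a unique point above the
Gauss point. Let $\wt\Psi(z,t)$ be its image in $\Sigma^\circ$. Using Proposition \ref{P:one}, let
$\wt\Psi(z,1)$ be the unique point above $\Psi(\varphi(z),1)$. Then $\wt\Psi$ lifts $\Psi$, and
$\wt\Psi(z,0)=z$.

\begin{Lem}
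The map $\wt\Psi$ is continuous.
\end{Lem}

\begin{proof}
At $t=1$ this holds because $\varphi$ is proper and has one-point fibers over $\theta(\C{B})$.

For $t<1$ it suffices to work on the compact space $\C{P}=\C{V}\times[0,t_1]$, where
$\C{V}=(\rho\varphi)^{-1}(\Delta)$ and $t_1<1$. Let $\B{D}$ be the polydisc $|g_l-1|\le t_1$ in the
torus acting on the coordinates $\xi_l$. Pull $\varphi$ back along the map
$\C{V}\times\B{D}\to\Omega_{\B{C}_p}$, $(z,g)\mapsto g\varphi(z)$. Let $\C{W}$ be the set of pairs
consisting of a point of this pull-back and a number $t\in[0,t_1]$ with all $|g_l-1|\le t$. Then
$\C{W}\to\C{P}$ is a map of compact Hausdorff spaces. Its fibers are the coverings of polydiscs
considered above, and the rational points form a continuous section $\beta$.

Let $\C{W}^0\subset\C{W}$ be the union of the connected components of the fibers which meet
$\beta$. We claim that it is closed. A point outside $\C{W}^0$ is separated from $\beta$ by a
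partition of its fiber into two closed sets. Enlarge them to disjoint open subsets of $\C{W}$. By
compactness these cover all nearby fibers, so nearby components through $\beta$ stay in the open
set containing $\beta$. This proves the claim.

The Gauss points form a continuous section $\C{P}\to\C{V}\times\B{D}$, so the set $\C{W}^1$ of
points above them is closed as well. Hence $\C{W}^0\cap\C{W}^1\to\C{P}$ is a continuous bijection
of compact Hausdorff spaces. Its inverse, followed by the projection to $\Sigma^\circ$, is
$\wt\Psi$.
\end{proof}

By Proposition \ref{P:one}, the set $\varphi^{-1}(\theta(\C{B}))$ is homeomorphic to $\C{B}$ and is
fixed pointwise by $\wt\Psi$. This proves part a) of the Second Main Theorem. By construction,
$\wt\Psi$ commutes with every automorphism of $\Sigma^\circ$ which lifts an element of
$\prod\PGL_d(L_i)$.

For b), note that $Y^{an}$ is a finite \'etale covering of a component
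$\Gamma_0\bs\Omega_{\B{C}_p}$ of $(X_{S,\bz})^{an}_{\B{C}_p}$. The group $T$ contains some
$U_\bn\times S'$ with $S'$ small for $\bn$. By \ref{E:unif} ii), each component of the pull-back of
$Y^{an}$ to $\Omega_{\B{C}_p}$ is dominated by a component of $\Sigma^\bn_{\B{C}_p}$. So it is one
of the spaces $\Sigma^\circ$. Its stabilizer $\Gamma$ has finite index in $\Gamma_0$, and
$Y^{an}=\Gamma\bs\Sigma^\circ$. The action of $\Gamma$ is free and properly discontinuous, because
this is so on $\Omega_{\B{C}_p}$. Now b) follows from a) and the equivariance of $\wt\Psi$. \qed

\section{On the generality of the results}

\begin{Emp}
The global input of the proofs is only \ref{E:unif}. So both Main Theorems also hold for the
quaternion Shimura varieties of \cite[\S5]{V2}, with $d=2$ and $L_i=F_{v_i}$.
\end{Emp}

\begin{Emp}
A blow-up is unavoidable in part c) of the First Main Theorem, because $\wh\Sigma^n$ is singular at
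every superspecial point for $n\ge1$. Indeed, suppose that $A$ is regular there. By
Theorem \ref{T:local} b), each $\delta_j$ is a unit times an $e$-th power. Then $A/\fr{m}_RA$ has
length at least $e^d$, whereas its length is $NQ^d<e^d$.
\end{Emp}

\begin{Emp}
The Second Main Theorem and part a) of the First hold for all the Shimura varieties of \cite{V2}
and at every depth. Part c) does not cover products in which two factors are wildly ramified,
since a product of log regular schemes need not be log regular. One would like to have semistable
models of the $\Sigma^n$ over finite extensions of $\breve L$. They would give regular models of
all the products after a finite extension of the base. We have not proved that such models exist.
The Second Main Theorem shows that their dual complexes would have contractible components.
\end{Emp}

\appendix
\section{Coverings of a polydisc}

The following statement is an analog of Raynaud's theorem \cite{Ra} on coverings of curves with good
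reduction. In Step 7 we apply it after an extension of scalars which makes all the radii equal to
one.

\begin{Prop}\label{P:disc}
Let $C$ be a complete algebraically closed extension of $\B{Q}_p$, and let $\B{D}$ be a closed unit
polydisc over $C$ with Gauss point $\eta$. Let $W\to\B{D}$ be a connected finite \'etale Galois
covering whose group $H$ has a normal $p$-subgroup with abelian quotient of order prime to $p$.
Then $W$, and hence every intermediate covering, has exactly one point above $\eta$.
\end{Prop}

\begin{proof}
The ring $\C{A}=\C{O}(\B{D})$ is factorial, so every cyclic covering is obtained by extracting a
root of a unit. Up to a constant, every unit $u$ satisfies $u(0)=1$ and $\|u-1\|<1$, so it has
roots of all orders prime to $p$. Hence $H$ is a $p$-group.

If the stabilizer of a point above $\eta$ is a proper subgroup, it lies in a normal subgroup of
index $p$. This gives a nontrivial cyclic covering of degree $p$ which splits at $\eta$. So it
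suffices to show that a unit $u$ as above which is a $p$-th power in $\C{H}(\eta)$ is a $p$-th
power in $\C{A}$.

Suppose first that $\B{D}$ is a disc, and let $u=g^p$ with $g\in\C{H}(\eta)$. Partial fractions give
an orthogonal decomposition $\C{H}(\eta)=\C{A}\oplus\C{A}_-$, in which the elements of $\C{A}_-$ of
norm one reduce to rational functions vanishing at infinity. Write $g=g_++g_-$. Since $|g-1|<1$,
the element $g_+$ is a unit of $\C{A}$ with reduction $1$. Assume that $g_-\ne0$. Then
$g/g_+=1+\lambda h$, where $\lambda\in C$, $0<|\lambda|<1$, $|h|=1$, and the reduction $\bar h$
vanishes at infinity. Divide $(1+\lambda h)^p-1\in\C{A}$ by a constant of absolute value
$\max(|\lambda|^p,|p\lambda|)$, and reduce. We find that $a\bar h^p+b\bar h$ is a polynomial, for
constants $a,b$ which are not both zero. It vanishes at infinity, so it is zero. Then $\bar h$ is
constant, and hence zero, a contradiction. Thus $g\in\C{A}$.

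In general, write the formal series $u^{1/p}$ with constant term $1$ as $\sum g_m$, where $g_m$ is
a homogeneous polynomial of degree $m$. Let $C'$ be a completed algebraic closure of $\C{H}(\eta)$,
and let $\xi\in\B{D}(C')$ be the tautological point. The map $t\mapsto t\xi$ sends the Gauss point
of the unit disc over $C'$ to $\eta$. By the case of a disc, $\sum g_m(\xi)t^m$ converges for
$|t|\le1$. Hence $\|g_m\|=|g_m(\xi)|$ tends to zero, and $u^{1/p}\in\C{A}$.
\end{proof}

\end{document}
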